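\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath, amssymb, mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{question}{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{mainprop}[maintheorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[Finite Images of Affine Space]
{Existence of Non-Contractible Finite Images of Affine Space}
\author{Claude}
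\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for all large $n$, there is a finite surjective morphism of
degree $9$ from $\CC^n$ onto a smooth affine variety that is not
contractible. This answers a question that goes back to work of Gurjar and
Kumar. More generally, every finite abelian $3$-group is the third homotopy
group of a smooth finite image of an affine space.

The examples are affine modifications. They are built from a family of cubic
self-maps of the projective line that is parametrized by $\CC^3$ and has a
prescribed point of total ramification over an affine quadric.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Unless another ground field is specified, varieties are complex, and
topological notions refer to the Euclidean topology. We call a variety $X$ a
\emph{finite image of affine space} if there is a finite surjective morphism
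$\Aff^n \to X$. Since $\Aff^n$ is affine, it amounts to the same to ask for a
proper surjective morphism.

A smooth finite image of affine space is simply connected and has the rational
homology of a point. The question whether it has to be contractible goes back
to the work of Gurjar~\cite{Gu80} and Kumar~\cite{Ku86}. We show that the
answer is negative.

\begin{maintheorem}\label{thm:A}
There is a smooth affine variety $X$ of dimension $7$ with
\[
  H_3(X;\ZZ) \simeq H_4(X;\ZZ) \simeq \ZZ/3
\]
such that, for all sufficiently large $n$, there is a finite surjective
morphism $\Aff^n \to X \times \Aff^{n-7}$ of degree $9$.
\end{maintheorem}

In particular, a Stein manifold that is a proper holomorphic image of $\CC^n$
need not be contractible. It also follows that a regular ring over which a
complex polynomial ring is finite need not become a polynomial ring after
adjoining any number of variables. The torsion can be made arbitrarily large.

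\begin{maintheorem}\label{thm:B}
For every finite abelian $3$-group $G$ there is a smooth affine finite image
$X$ of affine space with $\pi_3(X) \simeq H_3(X;\ZZ) \simeq G$.
\end{maintheorem}

Both theorems rest on a statement about self-maps of $\PP^1$. Consider the
smooth quadric
\[
  \Sigma \coloneqq \{p = 0\} \subset \Aff^3, \qquad p \coloneqq xy - z(z-1),
\]
together with its ruling
\[
  \ell \colon \Sigma \to \PP^1, \qquad (x,y,z) \mapsto (x:z) = (z-1:y),
\]
which is a Zariski locally trivial $\Aff^1$-bundle.

\begin{mainprop}\label{prop:C}
Let $d = 3^i$ with $i \geq 1$. There are two binary forms of degree $d$ with
coefficients in $\CC[x,y,z]$ and with non-zero constant resultant such that,
for every $\sigma \in \Sigma$, the self-map of $\PP^1$ that they define at
$\sigma$ is totally ramified at $\ell(\sigma)$.
\end{mainprop}

\subsection*{Context: finite images of affine and projective space}

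\subsubsection*{Surfaces}
A smooth finite image of $\Aff^2$ is isomorphic to $\Aff^2$; see
Miyanishi~\cite{Miy80} and Gurjar~\cite{Gu80}. A normal one is isomorphic to
$\Aff^2/G$ for a finite group $G \subset \GL_2$, and thus it is contractible;
see Gurjar--Shastri~\cite{GS85}.

\subsubsection*{Higher dimensions}
The fact that smooth finite images of affine space are simply connected and
rationally acyclic is due to Gurjar~\cite{Gu80}. Kumar~\cite{Ku86} studied the
problem for Stein spaces and proved that the second homotopy group vanishes as
well, which yields contractibility for smooth images of $\Aff^3$. Thus
Theorem~\ref{thm:B} concerns the first homotopy group that can be non-zero.

Feller and van Santen~\cite[Theorem~A.2]{FvS23} extended Gurjar's result to
proper surjective holomorphic maps $X' \to X$ between connected complex
manifolds of the same dimension: the cokernel on integral homology is
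annihilated by the degree, and the map on fundamental groups is onto if $X'$ is
rationally acyclic. By Theorem~\ref{thm:A}, this cokernel can be non-zero even
for $X' = \CC^n$.

\subsubsection*{Quotients}
The Conner conjecture, proved by Oliver~\cite{Ol76}, says that the quotient of
a Euclidean space by a continuous action of a compact Lie group is
contractible. Hence no action of a finite group on $\Aff^n$, linear or not,
leads to an example as in Theorem~\ref{thm:A}. Counterexamples to Zariski
cancellation, such as the recent one in~\cite{OAI26}, are contractible too.

\subsubsection*{Projective space}
The projective analog of the question has a positive answer in a strong form.
By a theorem of Lazarsfeld~\cite{La84}, every smooth finite image of $\PP^n$ is
isomorphic to $\PP^n$.

\subsection*{Proof strategy: a lens space inside a covering of affine space}

The proof has two steps, which are carried out in Sections~\ref{sec:finite}
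and~\ref{sec:families}.

\textbf{Step one.}
The forms from Proposition~\ref{prop:C} define a finite self-map of
$\Aff^3 \times \Aff^2$. The punctured lines $\ell(\sigma) \setminus \{0\}$,
$\sigma \in \Sigma$, sweep out a subvariety of
$\Aff^3 \times (\Aff^2 \setminus \{0\})$ whose inclusion is a homotopy
equivalence. By total ramification, this subvariety is the full preimage of its
image. The image, however, has the homotopy type of the lens space $S^3/\mu_d$.
We use the two subvarieties to define centers of affine modifications of
$\Aff^7$ in the sense of Kaliman--Zaidenberg~\cite{KZ99}. In the source we
obtain an $\Aff^5$-fibration over $\Aff^2$, which is stably an affine space by
a theorem of Asanuma~\cite{As87}. In the target, the torsion of the lens space
survives.

\textbf{Step two.}
Over $\Sigma$ itself, forms as in Proposition~\ref{prop:C} are easy to find;
the difficulty is to define them on all of $\Aff^3$. The cube map of $\PP^1$
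has two points of total ramification. We write down a loop of totally ramified
cubic maps, parametrized by a nodal curve, along which the first of these
points travels to the second. We then extend the loop to a family over
$\Aff^2$, using Gauss's duplication of binary quadratic forms and some
classical $K$-theory. An elementary transformation of source and target turns
this family into the required one.

\subsubsection*{Limits of the method}
Step one works in every degree $d$, whereas we carry out step two only for
powers of $3$. Moreover, the number of variables that have to be adjoined in
Asanuma's theorem is not specified, so we do not obtain an explicit $n$.

\begin{question}
Which finite abelian groups occur in Theorem~\ref{thm:B}? What is the least
dimension of a non-contractible smooth finite image of affine space?
\end{question}

\section{Finite morphisms from totally ramified families}\label{sec:finite}

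We begin with the terminology needed to state the result of this section.

\begin{definition}
Let $S$ be an affine variety. A \emph{family of degree $d$ over $S$} is a pair
$\varphi = (\varphi_1,\varphi_2)$ of forms of degree $d$ in $\OO(S)[w_1,w_2]$
such that, for every $\sigma \in S$, the specialization
$\varphi_\sigma \colon \Aff^2 \to \Aff^2$ vanishes only at the origin. We say
that $\varphi_\sigma$ is \emph{totally ramified} at a point of $\PP^1$ if this
point is the only preimage of its image under the induced self-map of $\PP^1$.
\end{definition}

The resultant of a family is a unit, so
$(w_1,w_2)^{2d-1} \subseteq (\varphi_1,\varphi_2)$. Therefore the self-map
$(\sigma,w) \mapsto (\sigma,\varphi_\sigma(w))$ of $S \times \Aff^2$ is finite
and surjective of degree $d^2$. We regard points of $\PP^1$ as lines in
$\Aff^2$.

\begin{definition}
A family $\varphi$ over $\Aff^3$ is \emph{adapted} if $\varphi_\sigma$ is
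totally ramified at $\ell(\sigma)$ for all $\sigma \in \Sigma$.
\end{definition}

\begin{theorem}\label{thm:cone}
Assume that there is an adapted family of degree $d \geq 2$. Then there is a
finite surjective morphism $X' \to X$ of degree $d^2$ between smooth
irreducible affine varieties of dimension $7$ such that:
\begin{enumerate}[label=\alph*), leftmargin=*]
  \item\label{cone:a} $X' \times \Aff^\nu \simeq \Aff^{7+\nu}$ for some
  $\nu \geq 0$;
  \item\label{cone:b} the reduced homology group $\widetilde H_i(X;\ZZ)$ is
  $\ZZ/d$ for $i = 3,4$ and is zero otherwise.
\end{enumerate}
\end{theorem}

\subsection{Affine modifications}

We need the following standard description of a modification with smooth
center; compare~\cite{KZ99}.

\begin{lemma}\label{lem:modification}
Let $T \to S$ be a smooth morphism of smooth affine varieties. Let
$h,f_1,f_2 \in \OO(T)$ be functions whose differentials relative to $S$ are
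linearly independent along $C \coloneqq \{h = f_1 = f_2 = 0\}$. For integers
$e_1,e_2 \geq 1$, let
\[
  B \coloneqq \OO(T)[f_1/h^{e_1}, f_2/h^{e_2}] \subseteq \OO(T)[1/h].
\]
Then $\Spec B$ is smooth over $S$, and $h$ cuts out a smooth divisor in it
that is isomorphic to $C \times \Aff^2$ over $C$. Moreover, $h$ is a
non-zero-divisor on every scheme-theoretic fiber of $\Spec B \to S$.
\end{lemma}

\begin{proof}
Let $\widetilde T \subset T \times \Aff^2$ be the subscheme given by
$h^{e_1}F_1 = f_1$ and $h^{e_2}F_2 = f_2$. Where $h \neq 0$, it projects
isomorphically to $T \setminus \{h = 0\}$, and its subscheme $\{h=0\}$ is
$C \times \Aff^2$. Along the latter, the relative differentials of $h$ and of
the two equations span the same space as $dh, df_1, df_2$, so they are
independent. Hence $\widetilde T$ is smooth over $S$, and $h$ cuts out a smooth
divisor in $\widetilde T$ and in each fiber. In particular, $h$ is a
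non-zero-divisor on all of these schemes, and thus $\OO(\widetilde T) = B$.
\end{proof}

\subsection{The construction of the morphism}\label{subsec:construction}

Fix an adapted family $\varphi$ of degree $d \geq 2$. In $\Aff^3 \times \Aff^2$
we consider the two line bundles over $\Sigma$
\[
  L \coloneqq \{(\sigma,w) \mid \sigma \in \Sigma,\ w \in \ell(\sigma)\},
  \quad
  M \coloneqq \{(\sigma,\eta) \mid \sigma \in \Sigma,\
  \eta \in \varphi_\sigma(\ell(\sigma))\},
\]
and we denote their ideals by $I_L$ and $I_M$. Let $L^\times$ and $M^\times$
be the complements of the zero sections. The projection
\begin{equation}\label{eq:bundle}
  L^\times \to \Aff^2 \setminus \{0\}, \qquad (\sigma,w) \mapsto w,
\end{equation}
is a base change of $\ell$, and hence it is an $\Aff^1$-bundle.

Let $Z'$ and $Z$ be two copies of $\Aff^3 \times \Aff^2 \times \Aff^2$ with
coordinates $(\sigma,w,\xi)$ and $(\sigma,\eta,\xi)$, respectively. Setting
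$\eta = \varphi_\sigma(w)$ gives a finite extension
$\OO(Z) \subset \OO(Z')$ of degree $d^2$. We put
\[
  h \coloneqq \xi_1\eta_1 + \xi_2\eta_2 - 1
\]
and define
\[
  A \coloneqq \OO(Z)\bigl[I_M/h^d\bigr], \qquad
  A' \coloneqq \OO(Z')\bigl[I_L/h,\ p/h^d\bigr].
\]
These are finitely generated domains of dimension $7$. Let
$X \coloneqq \Spec A$ and $X' \coloneqq \Spec A'$.

\begin{lemma}\label{lem:finite}
The following holds.
\begin{enumerate}[leftmargin=*]
  \item\label{finite:1} We have $A \subset A'$, and this extension is finite
  of degree $d^2$.
  \item\label{finite:2} The variety $X$ is smooth. The function $h$ cuts out a
  smooth divisor $E \subset X$, which is a locally trivial $\Aff^2$-bundle over
  $C \coloneqq (M \times \Aff^2) \cap \{h = 0\} \subset Z$.
  \item\label{finite:3} The morphism $w \colon X' \to \Aff^2$ is smooth, and
  $h$ is a non-zero-divisor on each of its scheme-theoretic fibers.
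\end{enumerate}
\end{lemma}

\begin{proof}
All assertions are local over $\Aff^3$. Over $\Aff^3 \setminus \Sigma$, the
rings $A$ and $A'$ are obtained from $\OO(Z)$ and $\OO(Z')$ by inverting $h$,
so there is nothing to prove. This also gives the degree.

On a small affine neighborhood $\Omega \subset \Aff^3$ of a point of $\Sigma$,
choose linear coordinates $(u_1,u_2)$ on the $w$-plane and $(v_1,v_2)$ on the
$\eta$-plane, with coefficients in $\OO(\Omega)$, such that $I_L = (p,u_2)$ and
$I_M = (p,v_2)$. As $\varphi$ is adapted, at each point of
$\Sigma \cap \Omega$ the form $v_2 \circ \varphi$ is a non-zero multiple of
$u_2^d$. After shrinking $\Omega$ and rescaling $v_2$, we therefore have
\[
  v_2 = u_2^d + p\,g \quad \text{for some } g \in \OO(\Omega)[w_1,w_2].
\]
Indicating restriction to $\Omega$ by a subscript, we get
\[
  A_\Omega = \OO(Z_\Omega)\Bigl[\frac{p}{h^d}, \frac{v_2}{h^d}\Bigr], \qquad
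  A'_\Omega = \OO(Z'_\Omega)\Bigl[\frac{p}{h^d}, \frac{u_2}{h}\Bigr], \qquad
  \frac{v_2}{h^d} = \Bigl(\frac{u_2}{h}\Bigr)^d + g\,\frac{p}{h^d}.
\]
The last equation shows that $A_\Omega \subset A'_\Omega$ and that $u_2/h$ is
integral over the finite $A_\Omega$-algebra $A_\Omega[w_1,w_2]$. This
proves~\eqref{finite:1}.

Where $h$ vanishes we have $\eta \neq 0$, and hence $w \neq 0$. There $dh$ is
non-zero in the $\xi$-directions, while $p$, $u_2$ and $v_2$ do not depend on
$\xi$. The differentials $dp$ and $dv_2$ are independent along $M$. Since
\eqref{eq:bundle} is smooth, $dp$ and $du_2$ are independent along $L^\times$
even relative to the $w$-plane. Thus \eqref{finite:2} and \eqref{finite:3}
follow from Lemma~\ref{lem:modification}, with $S$ a point and $S$ the
$w$-plane, respectively.
\end{proof}

\subsection{The source is stably an affine space}

We use the following structure theorem of Asanuma.

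\begin{theorem}[{\cite[Theorem~3.4]{As87}}]\label{thm:asanuma}
Let $R$ be a Noetherian ring and let $B$ be a finitely generated flat
$R$-algebra. Assume that $B \otimes_R \kappa$ is a polynomial ring in $m$
variables over $\kappa$ for the residue field $\kappa$ of every prime ideal of
$R$. Then, for some $\nu \geq 0$, the ring $B[t_1,\dots,t_\nu]$ is isomorphic
to the symmetric algebra of a projective module of rank $m$ over a polynomial
ring in $\nu$ variables over $R$. \qed
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cone}\ref{cone:a}]
By Lemma~\ref{lem:finite}\eqref{finite:3}, $A'$ is flat over
$R = \CC[w_1,w_2]$. In view of Theorem~\ref{thm:asanuma} and the
Quillen--Suslin theorem, it is enough to show that
$B \coloneqq A' \otimes_R \kappa$ is a polynomial ring in five variables for
the residue field $\kappa$ of every point of $\Spec R$. Since $h$ is a
non-zero-divisor in $B$, we have
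\[
  B = \kappa[x,y,z,\xi_1,\xi_2]\bigl[I_L/h,\ p/h^d\bigr].
\]
At the origin, $h = -1$ and we are done.

At any other point, $\varphi_1(w)$ and $\varphi_2(w)$ generate the unit ideal
of $\kappa[x,y,z]$, so they form a row of a matrix in $\SL_2(\kappa[x,y,z])$.
Thus
\[
  \kappa[x,y,z,\xi_1,\xi_2] = \kappa[x,y,z,h,\xi']
\]
for some $\xi'$. The ideal $I_L$ specializes to the ideal of the line
$\ell^{-1}(w_1:w_2)$. We may assume that this is $(y,z)$. Indeed, the affine
coordinates
\[
  \bigl(x,\ y - c(2z-1) + c^2x,\ z - cx\bigr)
  \quad\text{and}\quad (y,\ x,\ 1-z)
\]
leave the expression for $p$ unchanged, and they achieve this for
$(w_1:w_2) = (1:c)$ and $(w_1:w_2) = (0:1)$, respectively.

Write $y = hy_1$ and $z = hz_1$, and let
$B_0 \coloneqq \kappa[x,y_1,h,\xi']$. Then
\[
  B = B_0[z_1]\bigl[q(z_1)/h^{d-1}\bigr], \qquad
  q(z_1) \coloneqq p/h = z_1 + xy_1 - hz_1^2 .
\]
By Hensel's lemma there is $r \in B_0$ with $q(r) \in h^{d-1}B_0$. In
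\[
  q(z_1) - q(r) = (z_1 - r)\bigl(1 - h(z_1 + r)\bigr),
\]
the second factor is a unit modulo $h^{d-1}$. Hence the ideals
$(q(z_1),h^{d-1})$ and $(z_1 - r,h^{d-1})$ of $B_0[z_1]$ coincide. It follows
that $B = B_0[(z_1-r)/h^{d-1}]$, which is a polynomial ring in five variables
over $\kappa$.
\end{proof}

\subsection{The homology of the target}

\begin{proof}[Proof of Theorem~\ref{thm:cone}\ref{cone:b}]
All homology groups have integer coefficients. Let
$H \coloneqq \{h = 0\} \subset Z$ and $U \coloneqq Z \setminus H$. The morphism
$X \to Z$ is an isomorphism over $U$, and by
Lemma~\ref{lem:finite}\eqref{finite:2} it is transversal to $H$ with preimage
$E$. Hence there are compatible Thom isomorphisms
$H_i(X,U) \simeq H_{i-2}(E)$ and $H_i(Z,U) \simeq H_{i-2}(H)$. As $Z$ is
contractible, the boundary map $H_i(Z,U) \to \widetilde H_{i-1}(U)$ is an
isomorphism. The long exact sequence of the pair $(X,U)$ therefore reads
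\begin{equation}\label{eq:les}
  H_{i-1}(E) \to H_{i-1}(H) \to \widetilde H_i(X) \to
  H_{i-2}(E) \to H_{i-2}(H),
\end{equation}
where the outer maps are induced by $E \to H$.

Forgetting $\xi$ turns $H$ into an $\Aff^1$-bundle over
$\Aff^3 \times (\Aff^2 \setminus \{0\})$, and $C$ into an $\Aff^1$-bundle over
$M^\times$. Up to homotopy equivalences, $E \to H$ is thus the projection
\[
  \eta \colon M^\times \to \Aff^2 \setminus \{0\} \simeq S^3 .
\]
The map $L^\times \to M^\times$ induced by $\varphi$ is the quotient by the
group $\mu_d$ of $d$-th roots of unity. Since \eqref{eq:bundle} is
$\mu_d$-equivariant, $M^\times$ is homotopy equivalent to the lens space
$S^3/\mu_d$. Its homology groups in degrees $0,1,2,3$ are
$\ZZ,\ \ZZ/d,\ 0,\ \ZZ$, and $L^\times \to M^\times$ has degree $d$ on $H_3$.

As $\Aff^3$ is contractible, the composition
$L^\times \to M^\times \to \Aff^2 \setminus \{0\}$ is homotopic to the homotopy
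equivalence \eqref{eq:bundle} followed by one fixed map $\varphi_\sigma$. So it
has degree $d^2$ on $H_3$, and $H_3(E) \to H_3(H)$ is multiplication by
$\pm d$. Now \eqref{eq:les} gives $H_3(X) \simeq H_1(E) \simeq \ZZ/d$ and
$H_4(X) \simeq \ZZ/d$, and it shows that the other reduced homology groups
vanish.
\end{proof}

\section{Existence of adapted families}\label{sec:families}

Proposition~\ref{prop:C} asserts that there are adapted families of degree
$3^i$ for all $i \geq 1$. We derive it from the next statement, whose proof
takes up Subsections~\ref{subsec:hankel} and~\ref{subsec:filling}.

\begin{prop}\label{prop:loop}
There are a family $\psi$ of degree $3$ over $\Aff^2$ and a morphism
$\gamma \colon \Aff^1 \to \Aff^2$ with $\gamma(0) = \gamma(1)$ such that
$\psi_{\gamma(s)}$ is totally ramified at $(1:s)$ for every $s \in \Aff^1$.
\end{prop}

\subsection{From the loop to the quadric}

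\begin{proof}[Proof of Proposition~\ref{prop:C}]
We treat $d = 3$ first. Let $\psi$ and $\gamma$ be as in
Proposition~\ref{prop:loop}, and let $o \coloneqq \gamma(0)$. Choose
$e \in \CC[z]$ with $e \equiv 0 \bmod z^3$ and $e \equiv 1 \bmod (z-1)^3$. There
are $\varepsilon \in \CC[z]$ and $\delta \in \CC[z]^2$ such that
\[
  e = z + (z^2 - z)\,\varepsilon, \qquad
  \gamma(e) = o + (z^2 - z)^3\,\delta .
\]
The morphism
\[
  \pi \colon \Aff^3 \to \Aff^2, \qquad
  (x,y,z) \mapsto \gamma(e(z)) - x^3y^3\,\delta(z),
\]
is constant with value $o$ on $\Sigma$, and it agrees with $\gamma(e)$ modulo
$x^3$.

The vector $\psi_{\gamma(e)}(1,e) \in \CC[z]^2$ vanishes nowhere, so some
$g \in \GL_2(\CC[z])$ sends it to $(1,0)$. By total ramification, the second
component of $g\psi_{\gamma(e)}$ is a nowhere vanishing multiple of
$(w_2 - ew_1)^3$, and we scale $g$ so that it equals this cube. The family
$(P,Q) \coloneqq g \cdot \pi^*\psi$ over $\Aff^3$ then satisfies
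\[
  P(1,e) \equiv 1 \bmod x, \qquad Q = (w_2 - ew_1)^3 + x^3Q_1
\]
for some cubic form $Q_1$ over $\CC[x,y,z]$. We set
\[
  \Lambda(w_1,w_2) \coloneqq \bigl(w_1,\ (e - xy\varepsilon)w_1 - xw_2\bigr),
  \qquad
  \varphi \coloneqq \bigl(P \circ \Lambda,\ x^{-3}\,Q \circ \Lambda\bigr).
\]
The second component of $\varphi$ equals
$-(w_2 + y\varepsilon w_1)^3 + Q_1 \circ \Lambda$, so its coefficients are
polynomials. Where $x \neq 0$, the map $\Lambda$ is invertible, and thus
$\varphi_\sigma$ vanishes only at the origin. The same holds where $x = 0$,
because there
\[
  \varphi = \bigl(w_1^3,\ -(w_2 + y\varepsilon w_1)^3 + Q_1(1,e)\,w_1^3\bigr).
\]
Hence $\varphi$ is a family of degree $3$ over $\Aff^3$.

Let $\sigma = (x,y,z) \in \Sigma$ with $x \neq 0$. Then
$e - xy\varepsilon = z$, so $\Lambda$ maps $\ell(\sigma) = (x:z)$ to $(1:0)$.
As $\psi_{\pi(\sigma)} = \psi_{\gamma(0)}$ is totally ramified at $(1:0)$, the
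map $\varphi_\sigma$ is totally ramified at $\ell(\sigma)$. This is a closed
condition on $\sigma$, so it holds on all of $\Sigma$. Thus $\varphi$ is
adapted.

It remains to see that adapted families $\varphi$ and $\varphi'$ of degrees $d$
and $d'$ give rise to one of degree $dd'$. Every $\Aff^1$-bundle over an affine
variety has a section. Hence there is a morphism
$\vartheta \colon \Sigma \to \Sigma$ with
$\ell(\vartheta(\sigma)) = \varphi_\sigma(\ell(\sigma))$ for all
$\sigma \in \Sigma$. We extend it to a morphism $\Aff^3 \to \Aff^3$. Then
$\varphi'_{\vartheta(\sigma)} \circ \varphi_\sigma$ defines an adapted family of
degree $dd'$.
\end{proof}

\subsection{A loop of Hankel matrices}\label{subsec:hankel}

We use the classical description of rational functions by Hankel matrices; see
e.g.~\cite{Ca12}. Elements $m_0,\dots,m_4$ of a ring $R$ define a linear form
$\omega$ on the polynomials of degree at most $4$ in $R[T]$ by
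$\omega(T^i) = m_i$. The bilinear form $\omega(ff')$ on polynomials of degree
at most $2$ has determinant
\begin{equation}\label{eq:hankel}
  \det\omega = m_4(m_0m_2 - m_1^2) - m_0m_3^2 + 2m_1m_2m_3 - m_2^3 .
\end{equation}

\begin{lemma}\label{lem:hankel}
Let $R = \OO(\Aff^2)$ and assume that $\det\omega$ is a unit. Then there is a
family $\psi$ of degree $3$ over $\Aff^2$ with the following property. If the
specialization of $\omega$ at a point $\sigma \in \Aff^2$ vanishes on all
multiples of $(T-s)^3$, then $\psi_\sigma$ is totally ramified at $(1:s)$.
\end{lemma}

\begin{proof}
We identify polynomials with binary forms via $T = w_2/w_1$. The map
$f \mapsto (\omega(w_1f),\omega(w_2f))$ from cubic forms to $R^2$ is surjective,
since $\det\omega$ is a unit. Its kernel is projective of rank $2$, hence free.
Let $\psi_1,\psi_2$ be a basis. It specializes to a basis of the kernel at
every point.

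Suppose that at some point $\psi_i = l q_i$ for a linear form $l$. Then
$\langle q_1,q_2\rangle$ and $\langle lw_1,lw_2\rangle$ are two-dimensional
spaces of quadratic forms that are orthogonal to each other. This is impossible
for a non-degenerate bilinear form in dimension three. So $\psi$ is a family.
At a point $\sigma$ as in the statement, $(w_2 - sw_1)^3$ is a linear
combination of $\psi_1$ and $\psi_2$, which gives total ramification.
\end{proof}

The loop is given by the following linear form over $\QQ[s]$:
\[
  \omega_s(f) \coloneqq \tfrac12 f''(s) + \tau f'(s) + (\tau^2 - 3)f(s),
  \qquad \tau \coloneqq 3 - 6s .
\]
It vanishes on the multiples of $(T-s)^3$. Both for $s = 0$ and for $s = 1$,
its values on $1,T,\dots,T^4$ are $6,3,1,0,0$. In the basis
$1,\ T-s,\ (T-s)^2$, the associated bilinear form has the matrix
\[
  \begin{pmatrix}
    \tau^2 - 3 & \tau & 1 \\ \tau & 1 & 0 \\ 1 & 0 & 0
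  \end{pmatrix}.
\]
Hence $\det\omega_s = -1$, and the binary quadratic form
\[
  F_s(U,V) \coloneqq \omega_s\bigl((U + VT)^2\bigr)
\]
has determinant $-3$. Here the determinant of $m_0U^2 + 2m_1UV + m_2V^2$ is
$m_0m_2 - m_1^2$.

\subsection{Filling the loop}\label{subsec:filling}

In this subsection we work over $k \coloneqq \overline{\QQ} \subset \CC$. Let
$\Gamma$ be the nodal curve with coordinate ring
\[
  k[\Gamma] \coloneqq \{f \in k[s] \mid f(0) = f(1)\}.
\]
Thus $\omega_s$ and $F_s$ are defined over $k[\Gamma]$. We want to extend
$\omega_s$ to a plane while keeping its determinant constant.
Formula~\eqref{eq:hankel} will reduce this to the next lemma.

\begin{lemma}\label{lem:filling}
There are a closed embedding $\Gamma \subset \Aff^2 = \Spec k[a,b]$ and a
quadratic form $F = m_0U^2 + 2m_1UV + m_2V^2$ over $k[a,b]$ such that $F$
restricts to $F_s$ on $\Gamma$ and $m_2 \equiv 1 \bmod \det F$.
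\end{lemma}

\begin{proof}
We construct a form $G$ on the plane that has the two required properties up to
a change of variables on $\Gamma$ and on $\{\det G = 0\}$. Then we extend these
changes of variables to the plane.

\emph{The form $F_s$.} Let $\rho \coloneqq \sqrt3$ and
$\lambda \coloneqq \sqrt3 - 2$. Over $k[s]$ we have
\[
  F_s = l_+l_-, \qquad l_\pm \coloneqq V + (\tau \pm \rho)(U + sV).
\]
Writing $l_+ \wedge l_-$ for the determinant of the coefficient matrix, one
computes
\begin{equation}\label{eq:l}
  l_+ \wedge l_- = 2\rho, \qquad
  l_\pm|_{s=1} = \lambda^{\pm1}\, l_\pm|_{s=0}.
\end{equation}

\emph{The embedding.} Choose $\mu \in k$ with $\mu^2 = \lambda$, and let
$\theta \in k$ satisfy $(\theta+1)/(\theta-1) = \mu$. As $\lambda < 0$, the
numbers $\mu$ and $\theta$ are not real. In particular $\theta^3 \neq \theta$
and $3\theta^2 \neq 1$. With $t \coloneqq 2s - 1$, we set
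\[
  a = \kappa(\theta^2 - t^2), \qquad
  b = \rho\,\frac{t^3 - t}{\theta^3 - \theta},
\]
where $\kappa \in k^*$ is chosen below. These two functions generate
$k[\Gamma] = k[t^2, t^3 - t]$, so they embed $\Gamma$ into the plane. The
polynomial $b^2 - 3$ is a cubic in $t^2$, and it has a simple zero at
$t^2 = \theta^2$ because $3\theta^2 \neq 1$. Thus we can choose $\kappa$ so that
\[
  b^2 - 3 = a + a^2r
\]
holds on $\Gamma$ for a polynomial $r \in k[a]$ of degree one. From now on we
regard $a,b$ as coordinates of the plane, and we put
\[
  c \coloneqq 1 + ar, \qquad j \coloneqq 1 + 2ar, \qquad
  \Delta \coloneqq ac - b^2 .
\]
Note that $j^2 - 4rac = 1$. The irreducible polynomial $\Delta + 3$ generates
the ideal of $\Gamma$. Let $D \coloneqq \Spec k[a,b]/(\Delta)$. This curve is
disjoint from $\Gamma$.

\emph{The form $G$.} We define
\begin{align*}
  G &\coloneqq (bU + jV)^2 + \Delta\,(U^2 - 4rV^2) \\
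    &\,= ac\,U^2 + 2bj\,UV + (1 + 4rb^2)V^2 .
\end{align*}
Its determinant is $ac - b^2(j^2 - 4rac) = \Delta$. The formula comes from
composing $aU^2 + 2bUV + cV^2$ with itself in the sense of Gauss, but we only
use the identities that follow.

\emph{Comparison on $\Gamma$.} Since $b = \pm\rho$ for $t = \pm\theta$, the
functions
\[
  \alpha \coloneqq \kappa(\theta + t), \quad
  \alpha' \coloneqq \theta - t, \quad
  \beta \coloneqq (b - \rho)/\alpha', \quad
  \beta' \coloneqq (b + \rho)/\alpha
\]
lie in $k[s]$. They satisfy $\alpha\alpha' = a$, $\beta\beta' = c$,
$\alpha\beta' = b + \rho$ and $\alpha'\beta = b - \rho$. Let
\[
  n_+ \coloneqq \alpha\beta\,U + (\beta^2 + r\alpha^2)V, \qquad
  n_- \coloneqq \alpha'\beta'\,U + (\beta'^2 + r\alpha'^2)V .
\]
The four relations give
\begin{align*}
  \alpha\beta(\beta'^2 + r\alpha'^2)
    &= c(b+\rho) + ra(b-\rho) = bj + \rho, \\
  \alpha'\beta'(\beta^2 + r\alpha^2)
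    &= c(b-\rho) + ra(b+\rho) = bj - \rho, \\
  (\beta^2 + r\alpha^2)(\beta'^2 + r\alpha'^2)
    &= c^2 + r(4b^2 - 2ac) + r^2a^2 = 1 + 4rb^2 .
\end{align*}
Hence $G = n_+n_-$ over $k[s]$, and $n_+ \wedge n_- = 2\rho$. When we pass from
$s = 0$ to $s = 1$, the values of $b$ and $r$ do not change, $\alpha$ and
$\beta$ are multiplied by $\mu$, and $\alpha'$ and $\beta'$ are multiplied by
$\mu^{-1}$. Therefore
\[
  n_\pm|_{s=1} = \lambda^{\pm1}\, n_\pm|_{s=0}.
\]
Together with \eqref{eq:l}, this shows that the unique matrix $g_\Gamma$ with
$n_\pm \circ g_\Gamma = l_\pm$ lies in $\SL_2(k[s])$ and takes the same value
at $0$ and $1$. So $g_\Gamma \in \SL_2(k[\Gamma])$ and $G \circ g_\Gamma = F_s$.
By Lemma~\ref{lem:node}, the class of $g_\Gamma$ in $SK_1(k[\Gamma])$ is
trivial.

\emph{Comparison on $D$.} On $D$ we have $b^2 = ac$ and $G = (bU + jV)^2$.
Thus
\[
  g_D \coloneqq \begin{pmatrix} j & -4rb \\ -b & j \end{pmatrix}
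  \in \SL_2(k[D]) \quad\text{satisfies}\quad G \circ g_D = V^2 .
\]
We claim that $g_D$ is trivial in $SK_1(k[D])$. The class of a matrix in
$\SL_2$ with first row $(f,f')$ is the Mennicke symbol $[f,f']$. This symbol is
multiplicative in each entry, and it does not change if a multiple of one entry
is added to the other; see \cite[Ch.~VI, \S3]{Lam06}. Conjugating $g_D$ by
$\left(\begin{smallmatrix} 0 & 1 \\ -1 & 0 \end{smallmatrix}\right)$ shows that
its class is $[j,b]$. Now $a$ and $c$ are comaximal in $k[a]$, and $j$ is
congruent to $1$ modulo $a$ and to $-1$ modulo $c$. Choose $u \in k[a]$
congruent to $1$ modulo $a$ and to $\sqrt{-1}$ modulo $c$. Then
$u^2 \equiv j \bmod ac$, and so
\[
  [j,b] = [u^2,b] = [u,b^2] = [u,ac].
\]
The last symbol comes from $SK_1(k[a]) = 0$. This proves the claim.

\emph{Conclusion.} We have
$k[a,b]/(\Delta(\Delta+3)) = k[D] \times k[\Gamma]$. By
Lemma~\ref{lem:extension}, there is $g \in \SL_2(k[a,b])$ that restricts to
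$g_D$ and to $g_\Gamma$. The form $F \coloneqq G \circ g$ has determinant
$\Delta$. It equals $F_s$ on $\Gamma$ and $V^2$ on $D$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loop}]
Take $\Gamma \subset \Aff^2$ and $m_0,m_1,m_2$ from Lemma~\ref{lem:filling}. The
polynomial $\Delta = m_0m_2 - m_1^2$ divides $m_2 - 1$ and equals $-3$ on
$\Gamma$. Choose $f \in k[a,b]$ that restricts to $-\omega_s(T^3)/3$ on
$\Gamma$, and define the polynomials
\[
  m_3 \coloneqq \Delta f, \qquad
  m_4 \coloneqq \frac{m_2^3 - 1}{\Delta} + m_0\Delta f^2 - 2m_1m_2f .
\]
By \eqref{eq:hankel}, the corresponding linear form $\omega$ has
$\det\omega = -1$. On $\Gamma$, the forms $\omega$ and $\omega_s$ agree on
$1,T,T^2,T^3$ and have the same determinant. As $\Delta$ is a unit on $\Gamma$,
they also agree on $T^4$.

We extend scalars to $\CC$. Let $\gamma \colon \Aff^1 \to \Gamma \subset \Aff^2$
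be the normalization, and let $\psi$ be the family that Lemma~\ref{lem:hankel}
associates with $\omega$. The specialization of $\omega$ at $\gamma(s)$ is
$\omega_s$, which vanishes on the multiples of $(T-s)^3$. Hence
$\psi_{\gamma(s)}$ is totally ramified at $(1:s)$.
\end{proof}

\subsection{The proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:C}, we may apply Theorem~\ref{thm:cone} with $d = 3$.
For $n \geq 7 + \nu$, the morphism
\[
  \Aff^n \simeq X' \times \Aff^{n-7} \to X \times \Aff^{n-7}
\]
is finite and surjective of degree $9$, and $X$ has the stated homology.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $d = 3^i$ with $i \geq 1$. Proposition~\ref{prop:C} and
Theorem~\ref{thm:cone} provide a smooth affine finite image
$X \times \Aff^\nu$ of affine space with $H_2 = 0$ and $H_3 \simeq \ZZ/d$. It is
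simply connected by Gurjar's theorem; see \cite{Gu80} or
\cite[Theorem~A.2]{FvS23}. By the Hurewicz theorem it is $2$-connected with
$\pi_3 \simeq \ZZ/d$. Now write $G$ as a product of cyclic groups and take the
product of the corresponding varieties.
\end{proof}

\appendix

\section{Extending matrices from plane curves}

Here we prove the two facts from algebraic $K$-theory that were used in
Lemma~\ref{lem:filling}. The first relies on the cancellation theorem of
Murthy--Swan~\cite{MS76} and Suslin~\cite{Su77}: over a finitely generated
algebra of dimension $2$ over an algebraically closed field, every stably free
module of rank $2$ is free.

\begin{lemma}\label{lem:extension}
Let $k$ be an algebraically closed field, let $R = k[a,b]$, and let $f \in R$
be non-constant. If $g \in \SL_2(R/(f))$ has trivial class in $SK_1(R/(f))$,
then $g$ lifts to $\SL_2(R)$.
\end{lemma}

\begin{proof}
The fiber product $B \coloneqq R \times_{R/(f)} R$ is isomorphic to
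$R[t]/(t^2 - ft)$, so it is a finitely generated reduced $k$-algebra of
dimension $2$. By Milnor patching \cite[\S2]{Mi71},
\[
  P \coloneqq \{(v_1,v_2) \in R^2 \times R^2 \mid g\,\bar v_1 = \bar v_2\}
\]
is a projective $B$-module of rank $2$, and its base changes along the two
projections $B \to R$ are the two copies of $R^2$. For large $m$, the block
matrix $g \oplus 1_m$ is a product of elementary matrices, and hence it lifts to
$\GL_{m+2}(R)$. Therefore $P \oplus B^m$ is free. By the cancellation theorem,
$P$ is free. A basis of $P$ gives matrices $g_1,g_2 \in \GL_2(R)$ with
$g\,\bar g_1 = \bar g_2$. Thus $g_2g_1^{-1}$ lifts $g$. Its determinant is a
constant, which must be $1$.
\end{proof}

The second fact is a special case of the known computation of $SK_1$ of a node;
compare Krusemeyer~\cite{Kr73}. It is the reason for working over
$\overline{\QQ}$.

\begin{lemma}\label{lem:node}
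Let $k = \overline{\QQ}$ and $R = \{f \in k[s] \mid f(0) = f(1)\}$. Then
$SK_1(R) = 0$.
\end{lemma}

\begin{proof}
Let $S \coloneqq k[s]$ and $I \coloneqq s(s-1)S \subset R$. Since $R/I = k$, the
map $SK_1(R,I) \to SK_1(R)$ is surjective. The kernel of
$K_1(R,I) \to K_1(S,I)$ is a quotient of $\Omega_{S/R} \otimes_S I/I^2$; see
\cite{Sw71} and \cite{GW83}. The normalization of a node is unramified, so
$\Omega_{S/R} = 0$ and $SK_1(R,I)$ injects into $SK_1(S,I)$. Finally, consider
the exact sequence \cite[\S6]{Mi71}
\[
  K_2(k) \times K_2(k) = K_2(S/I) \to SK_1(S,I) \to SK_1(S) = 0 .
\]
The group $K_2(k)$ is torsion, since $K_2$ of every number field is torsion by
Garland~\cite{Ga71}. It is also uniquely divisible, since $k$ is algebraically
closed; see Bass--Tate~\cite{BT73}. Hence $K_2(k) = 0$, and the lemma follows.
\end{proof}

\end{document}
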